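\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand{\zd}{\mathbb{Z}^{d}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Jm}{J_{\max}}
\newcommand{\bG}{\beta_{\mathrm{G}}}
\newcommand{\bh}{\widehat{\beta}}
\newcommand{\conn}{\leftrightarrow}

\begin{document}

\title{Lifshits tails for the Lee--Yang zeros of random ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
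An Ising ferromagnet on $\zd$, $d\ge2$, with bounded i.i.d.\ couplings has a
non-random integrated density $N$ of Lee--Yang zeros. We show that its free
energy is singular at zero field exactly at and below the critical temperature
of the homogeneous model with the largest coupling. No dilution is needed for
this Griffiths singularity. Below that temperature, and as long as averaged
correlations decay exponentially, $N$ has a Lifshits tail: $\ln N(\theta)$ is
of order $-1/\theta$, as predicted by Bray and Huifang. The limit of
$\theta\ln N(\theta)$ is $-\pi/2$ times the least relative entropy that a
stationary environment has to spend per unit of spontaneous magnetisation. This
identity is proved at every such temperature if the largest coupling has
positive probability, and at all but countably many in general.
\end{abstract}

\section*{Introduction}

The Lee--Yang theorem \cite{LeYa52} places the zeros of a ferromagnetic
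partition function on the imaginary axis of the magnetic field. Their limiting
distribution determines the free energy, much as the integrated density of
states encodes the spectrum of a random operator. In a disordered magnet, rare
strongly coupled regions can be ordered while the system as a whole is not.
Griffiths \cite{Gri69} discovered that, in a diluted magnet, this drives zeros
to the origin well above the critical temperature. We prove that the same
happens for every bounded distribution of ferromagnetic couplings. Our main
result determines how many zeros come close to the origin.

The strategy is taken from the work of Kirsch and M\"uller \cite{KiMu06} on
percolation Laplacians; see \cite{KhKi06,HeMu26} for related results on other
random graphs. They bound the lowest non-zero eigenvalue of a cluster from
below in terms of its size, combine this with the exponential decay of the
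cluster-size distribution, and match the result with clusters of a special
shape. Here zeros replace eigenvalues, and Fortuin--Kasteleyn clusters replace
percolation clusters. These clusters fluctuate thermally and do not split the
problem into independent blocks. We therefore need a substitute for the block
decomposition (Lemma~\ref{interlace}) and one for the Cheeger inequality
(Proposition~\ref{zerofree}).

In the physics literature the strength of the singularity has been discussed
since \cite{Har75,Imr77}, and the analogy with Lifshits tails is stressed in
\cite{Bra87}. Bray and Huifang \cite{BrHu89} argued heuristically that, for
short-range models, the density of zeros at the field $\mathrm{i}\theta$
vanishes like $\exp\{-A/|\theta|\}$, with $A$ depending on the temperature.
This form is used in the analysis of experiments \cite{ChGo06}.

Rigorous results are much less precise. Non-analyticity was proved for diluted
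magnets in \cite{Gri69,Sut82}, by arguments that use the finite clusters which
dilution creates. Infinite differentiability in parts of the Griffiths phase
was established in \cite{FrIm84,DrKl95}. For the homogeneous model,
analyticity in the whole high-temperature phase was proved in \cite{Ott20}. We
know of no earlier proof of the singularity for general couplings bounded away
from zero, or of the Bray--Huifang law, and of no formula for $A$. Our lower
bound relies on the monotonicity of Ursell functions, due to Camia, Jiang and
Newman \cite{CaJi23}, and on the theory of the homogeneous ordered phase
\cite{Pis96,Bod05,Bod06,DuGo20}. That the constant solves an entropy problem is
in the tradition of Donsker and Varadhan \cite{DoVa75}.

Section~\ref{defres} introduces the model and states the results, the main one
being Theorem~\ref{main}. Section~\ref{proofs} contains the proofs.

\section{Definitions and Results}\label{defres}

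\subsection{Random ferromagnets}

Let $d\ge2$, and attach a coupling $K_e\in[0,\infty[$ to each
nearest-neighbour edge $e$ of $\zd$. For finite $V\subset\zd$, we write
$\langle\,\cdot\,\rangle_V$ for the expectation on $\{-1,1\}^V$ with weights
$\exp\{\sum_{e=\{x,y\}\subset V}K_e\sigma_x\sigma_y\}$. The boundary
$\partial V$ consists of the sites of $V$ with a neighbour outside $V$. Fixing
the spins on $\partial V$ to be $+1$ gives $\langle\,\cdot\,\rangle_V^+$.
Distances are taken in the maximum norm, and $\Lambda_r(x)$ is the cube of
radius $r$ around $x$. We put
\[
  m_r(x):=\langle\sigma_x\rangle^+_{\Lambda_r(x)},\qquad
  m_\infty(x):=\lim_{r\to\infty}m_r(x).
\]
By Griffiths' inequalities, $m_r(x)$ increases with $K$ and decreases with $r$.

Let $\phi_V$ and $\phi_V^1$ be the free and the wired random-cluster measure,
with edge parameters $1-\e^{-2K_e}$ and cluster weight $2$. Let $\phi$ be the
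increasing limit of $\phi_V$ as $V\uparrow\zd$. We use the following standard
facts \cite{Gri06}. Spins are obtained by giving independent fair signs to the
clusters, and $\langle\sigma_x\rangle_V^+=\phi_V^1(x\conn\partial V)$. The
measures increase stochastically with $K$. Given the edges outside a region,
the law inside is the random-cluster measure with the induced boundary
condition, and it lies between the free and the wired one. For $T\subset\zd$,
let $C(T)$ be the union of $T$ and all clusters that meet $T$, and write
$C(x):=C(\{x\})$.

A cube $\Lambda_w(z)$ is called \emph{regular} if the configuration inside it
has a cluster that touches all $2d$ faces and contains every open path in
$\Lambda_w(z)$ of diameter at least $w/2$. We need the following known results
for constant couplings.

\begin{proposition}\label{pure}
There is $\beta_c\in\,]0,\infty[$ with the following properties for
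$K_e\equiv K$.
\begin{enumerate}
\item If $K<\beta_c$, then $\sup_V\langle\sigma_0\sigma_x\rangle_V$ decays
exponentially in $|x|$.
\item If $K\ge\beta_c$, the infinite-volume magnetisation in a small field
$h>0$ is at least $ch^{1/3}$ for some $c>0$. If $K>\beta_c$, then
$m_\infty(0)>0$.
\item If $K>\beta_c$, the probability that $\Lambda_w(0)$ is regular tends to
one as $w\to\infty$, uniformly in the boundary condition imposed on
$\Lambda_{2w}(0)$.
\item If $K>\beta_c$, there is $c>0$ such that
$\phi^1_{\Lambda_w(0)}(e\text{ open})-\phi_{\Lambda_w(0)}(e\text{ open})
\le\e^{-cw}$ for all edges $e$ at the origin and all large $w$.
\end{enumerate}
\end{proposition}

Parts (i) and (ii) are from \cite{AiBa87}. For $d\ge3$, part (iii) is the
coarse graining of \cite{Pis96} combined with \cite{Bod05,Bod06}, and part (iv)
is from \cite{DuGo20}. For $d=2$ both follow from subcritical exponential decay
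by duality; see also \cite{CoMe04}.

\begin{definition}
Let $(J_e)$ be i.i.d., non-negative, bounded and not almost surely constant,
with joint law $\PP$ and essential supremum $\Jm$. The \emph{random
ferromagnet} at inverse temperature $\beta>0$ has the couplings
$K_e=\beta J_e$. We set $\bG:=\beta_c/\Jm$. We let $\bh\in\,]0,\infty]$ be the
supremum of all $\beta$ for which
$\sup_V\EE\langle\sigma_0\sigma_x\rangle_V$ decays exponentially in $|x|$. The
interval $]\bG,\bh[$ is called the \emph{Griffiths phase}.
\end{definition}

\subsection{Lee--Yang zeros}

Let $S_V:=\sum_{x\in V}\sigma_x$. The normalised partition function in the
imaginary field $\mathrm{i}\theta$ is
\begin{equation}\label{Zdef}
  Z_V(\theta):=\langle\e^{\mathrm{i}\theta S_V}\rangle_V
  =\phi_V\Bigl[\,\prod_{\text{clusters }C}\cos(\theta|C|)\Bigr],
  \qquad Z_\varnothing:=1 .
\end{equation}

\begin{proposition}\label{LY}
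Let $V$ be finite and $K\ge0$ arbitrary.
\begin{enumerate}
\item All zeros of the entire function $Z_V$ are real. If
$\theta_1\le\theta_2\le\dots$ are the positive ones, then
$\langle\e^{hS_V}\rangle_V=\prod_j(1+h^2/\theta_j^2)$.
\item For every $k\in\mathbb{N}$, the sum $s_k(V):=\sum_j\theta_j^{-2k}$ is
non-decreasing in each coupling.
\end{enumerate}
\end{proposition}

Part (i) is the Lee--Yang theorem together with Hadamard's factorisation
\cite{LeYa52,New75}. It shows that the $2k$-th cumulant of $S_V$ equals
$(-1)^{k-1}(2k)!\,s_k(V)/k$. Hence part (ii) follows from the main theorem of
\cite{CaJi23}, which says that $(-1)^{k-1}$ times any joint cumulant of $2k$
spins is non-decreasing in each coupling.

\begin{definition}
For $\theta>0$, let $N_V(\theta)$ be the number of zeros of $Z_V$ in
$]0,\theta]$, counted with multiplicity.
\end{definition}

\subsection{Results}

Limits $\Lambda\uparrow\zd$ are taken along centred cubes.

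\begin{lemma}\label{limit}
For all $\beta,\theta>0$ the limit
$N(\theta):=\lim_{\Lambda\uparrow\zd}N_\Lambda(\theta)/|\Lambda|$ exists almost
surely and in the mean, and it is not random. Almost surely, for all real $h$,
\begin{equation}\label{frep}
  f(h):=\lim_{\Lambda\uparrow\zd}
  \frac{\ln\langle\e^{hS_\Lambda}\rangle_\Lambda}{|\Lambda|}
  =\int_0^\infty\ln\Bigl(1+\frac{h^2}{\theta^2}\Bigr)\,\dd N(\theta).
\end{equation}
\end{lemma}

We call $N$ the \emph{integrated density of zeros}. Up to normalisation, $f$ is
the quenched free energy.

\begin{theorem}\label{singular}
The function $f$ is real analytic at $h=0$ if and only if $\beta<\bG$.
\end{theorem}

To describe the singularity, consider translation-invariant probability
measures $Q$ for $J$ on the compact space $[0,\Jm]^{\text{edges}}$. Let
$H_\Lambda(Q)$ be the relative entropy of $Q$ with respect to $\PP$ on the
edges of $\Lambda$, and let
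$H(Q):=\lim_{\Lambda\uparrow\zd}H_\Lambda(Q)/|\Lambda|$. The spontaneous
magnetisation of $Q$ is $m_\beta(Q):=\int m_\infty(0)\,\dd Q$, computed with
the couplings $\beta J$.

\begin{definition}
The \emph{entropy cost of order} is
\begin{equation}\label{Idef}
  I(\beta):=\inf\Bigl\{\frac{H(Q)}{m_\beta(Q)}\;:\;
  Q\text{ translation invariant},\ m_\beta(Q)>0\Bigr\}.
\end{equation}
\end{definition}

\begin{lemma}\label{phase}
\begin{enumerate}
\item If $\EE\tanh(\beta J_e)<\tanh\beta_c$, then $\beta<\bh$. In particular,
the Griffiths phase is never empty.
\item The function $I$ is non-increasing, finite for $\beta>\bG$ and positive
for $\beta<\bh$.
\end{enumerate}
\end{lemma}

We can now state the main result.

\begin{theorem}\label{main}
Let $d\ge2$ and $\beta\in\,]\bG,\bh[$. Then $f$ is infinitely differentiable,
and there are constants $c,C\in\,]0,\infty[$ such that
\begin{equation}\label{order}
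  \e^{-C/\theta}\le N(\theta)\le\e^{-c/\theta}
\end{equation}
for all small $\theta>0$. Suppose in addition that $\PP(J_e=\Jm)>0$, or that
$I$ is left-continuous at $\beta$. Then
\begin{equation}\label{exact}
  \lim_{\theta\downarrow0}\theta\ln N(\theta)=-\frac{\pi}{2}\,I(\beta)
\end{equation}
and
\begin{equation}\label{gevrey}
  \lim_{k\to\infty}
  \biggl(\frac{|f^{(2k)}(0)|}{[(2k)!]^2}\biggr)^{1/2k}
  =\frac{2}{\pi I(\beta)} .
\end{equation}
\end{theorem}

\begin{remarks}
\begin{enumerate}
\item Since $I$ is monotone, \eqref{exact} and \eqref{gevrey} hold for all but
countably many $\beta$ in the Griffiths phase, whatever the distribution. They
hold for all $\beta$ in that phase for bond-diluted magnets and for couplings
with finitely many values.
\item A region with magnetic moment $\pm n$ contributes a factor
$\cos(n\theta)$ to \eqref{Zdef}, and hence a zero at $\pi/2n$. The cheapest
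such region has probability about $\e^{-I(\beta)n}$. As for the Dirichlet
Laplacian in \cite{KiMu06}, cubes suffice for the lower bound. The Lifshits
exponent $1$ in \eqref{order} is nevertheless independent of $d$, because the
first zero scales like an inverse volume.
\item If $\PP(J_e>0)$ lies below the percolation threshold, then $\bh=\infty$,
by the exponential decay of subcritical connectivities. In this case
\eqref{order} holds for all $\beta>\bG$.
\item One expects spontaneous magnetisation to set in at $\bh$. We do not prove
this, and Theorem~\ref{main} makes no claim for $\beta\ge\bh$.
Theorem~\ref{singular} has no such restriction.
\end{enumerate}
\end{remarks}

\section{Proofs}\label{proofs}

The first lemma is the analogue of the rank-one bound for eigenvalue counting
functions. Its proof is the classical argument for real-rooted pencils.

\begin{lemma}[Interlacing]\label{interlace}
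Changing one coupling changes $N_V(\theta)$ by at most one.
\end{lemma}

\begin{proof}
Put $t=\tanh K_e\in[0,1[$. Up to a positive factor, $Z_V$ equals $F_t=F+tG$,
where $F$ and $G$ are trigonometric polynomials that are real on the real axis
and do not depend on $t$. The zeros of $F_t$ are real, depend continuously on
$t$ and avoid the origin. Let $t_0<t_1$. Since $N_V$ is right-continuous, we
may assume $F_{t_0}(\theta)F_{t_1}(\theta)\ne0$. Then the affine function
$t\mapsto F_t(\theta)$ has at most one zero $t_*\in\,]t_0,t_1[$, and if it has
one, then $G(\theta)\ne0$. The zeros of $F_t$ near $\theta$ solve
$F_{t_*}/G=t_*-t$. If $\theta$ were a multiple zero of $F_{t_*}$, this equation
would have non-real solutions for small $t_*-t$ of at least one sign. So the
zero is simple, and at most one zero passes through $\theta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{limit}]
Proposition~\ref{LY}(i) with $h=\theta$ gives
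$2^{N_V(\theta)}\le\e^{\theta|V|}$, that is,
\begin{equation}\label{apriori}
  N_V(\theta)\le\theta|V|/\ln2 .
\end{equation}
Split $\Lambda$ into translates of a cube $B$ with $\ell^d$ sites and a
remainder with $o(|\Lambda|)$ sites. Set the at most
$d|\Lambda|/\ell+o(|\Lambda|)$ couplings between different parts to zero. The
counting function is then the sum of those of the parts. By
Lemma~\ref{interlace}, \eqref{apriori} and the law of large numbers, all limit
points of $N_\Lambda(\theta)/|\Lambda|$ lie almost surely within $d/\ell$ of
$\EE N_B(\theta)/\ell^d$. Letting $\ell\to\infty$ proves the first claim. By
monotonicity, almost surely the convergence holds at all continuity points of
$N$. Finally,
\[
  \ln\langle\e^{hS_\Lambda}\rangle_\Lambda
  =\int_0^\infty\frac{2h^2N_\Lambda(\theta)}{\theta(\theta^2+h^2)}\,\dd\theta ,
\]
so \eqref{frep} follows from \eqref{apriori} by dominated convergence.
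\end{proof}

We turn to two deterministic estimates for the first zero. The lower bound says
that thermally improbable clusters are harmless, and that all others act as
they would at zero temperature. The induction on ratios of partition functions
is modelled on Dobrushin's treatment of cluster expansions \cite{Dob96}. An
\emph{$n$-piece} is a connected subset of $\zd$ with at most $n$ sites. By
walking around a spanning tree, one writes any connected set of $s$ sites as a
union of at most $\lceil2s/n\rceil$ $n$-pieces.

\begin{proposition}[Zero-free interval]\label{zerofree}
Given $\eta\in\,]0,1[$, $\kappa>0$ and $j_0\in\mathbb{N}$, there is $n_0$ with
the following property. Let $n\ge n_0$, let $U$ be finite, and suppose that
\begin{equation}\label{hyp}
  \phi_U(|C(x)|\ge n)\le\e^{-\kappa n},\qquad
  \phi_U(|C(T)|\ge jn)\le\e^{-\kappa jn}
\end{equation}
for all $x\in U$, all $n$-pieces $T$ that meet $U$, and all integers
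$j\ge j_0$. Then $Z_U(\theta)>0$ for $0\le\theta\le(1-\eta)\pi/2n$.
\end{proposition}

\begin{proof}
Fix such a $\theta$. Put $\tau:=\tan((1-\eta)\pi/2)$,
$\alpha:=\e^{-\tau\pi j_0/2}$ and $\Gamma:=4/\alpha$. Note that
$\cos(\theta s)\ge\e^{-\tau\theta s}$ for $0\le s\le n$. By monotonicity,
\eqref{hyp} is inherited by every $V\subseteq U$. We show by induction on $|V|$
that
\begin{equation}\label{ratio}
  Z_V>0\quad\text{and}\quad
  \Gamma^{-1}\le Z_V/Z_{V\setminus T}\le\Gamma
  \quad\text{for all $n$-pieces }T .
\end{equation}
This is trivial for $V=\varnothing$. In the induction step we may assume that
$T$ meets $V$.

We couple $\omega\sim\phi_V$ with $\omega'\sim\phi_{V\setminus T}$, where
$\omega'$ is closed on the edges touching $T$. Reveal, one at a time, the edges
of $V$ that touch the part of $C:=C(T)$ found so far in $\omega$. Sample both
states from their conditional laws with a common uniform variable, so that
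$\omega'\le\omega$. When the exploration stops, all edges leaving $C$ are
closed in both configurations. Both conditional laws on $V\setminus C$ are then
$\phi_{V\setminus C}$. Write $\mathsf{E}$ for the expectation in this coupling,
and put $W:=Z_{V\setminus C}/Z_{V\setminus T}$. By \eqref{Zdef},
\begin{equation}\label{coupled}
  Z_V/Z_{V\setminus T}=\mathsf{E}[aW],\qquad 1=\mathsf{E}[a'W].
\end{equation}
Here $a$ is the product of the cosines of the $\omega$-clusters in $C\cap V$,
and $a'$ is that of the $\omega'$-clusters in $(C\cap V)\setminus T$. In
particular, $|a|,|a'|\le1$.

The set $C$ is connected in $\zd$. Removing it from $V\setminus T$ piece by
piece, we get $0<W\le\Gamma^{\lceil2|C|/n\rceil}$ from the induction
hypothesis. Let $\mathcal{E}$ be the event that $|C|<j_0n$ and that every
$\omega$-cluster meeting $T$ has fewer than $n$ sites. On $\mathcal{E}$ we have
$a,a'\in[\alpha,1]$. Moreover, \eqref{hyp} gives
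\[
  \delta:=\mathsf{E}[W;\mathcal{E}^c]
  \le\Gamma^{2j_0}n\,\e^{-\kappa n}
  +\sum_{j\ge j_0}\Gamma^{2j+2}\e^{-\kappa jn}\le\frac{\alpha}{4}
\]
if $n_0$ is large. The second identity in \eqref{coupled} now yields
$1-\delta\le\mathsf{E}[W;\mathcal{E}]\le(1+\delta)/\alpha$. The first one gives
\[
  \frac{\alpha}{2}\le\alpha(1-\delta)-\delta\le\frac{Z_V}{Z_{V\setminus T}}
  \le\frac{1+\delta}{\alpha}+\delta\le\Gamma .
\]
This proves \eqref{ratio}.
\end{proof}

The upper bound on the first zero requires a cube that is ordered under free
boundary conditions. The next lemma shows that a sparse grid of homogeneous
walls achieves this, whatever the couplings between the walls are. The use of
regular cubes to screen off boundary conditions follows \cite{DuGo20}.

\begin{lemma}[Ordered cubes]\label{ordered}
Let $K_*>\beta_c$ and $\eta>0$. There are $R\in\mathbb{N}$ and a periodic set
of edges, the \emph{walls}, such that the following holds for all sufficiently
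large cubes $B=[0,\ell R]^d\cap\zd$, $\ell\in\mathbb{N}$. At most $\eta|B|$
edges of $B$ are wall edges. For every choice of couplings that equals $K_*$ on
the walls, there is a number $M$ with
\begin{equation}\label{orderedeq}
  M\ge\sum_{x\in B}\langle\sigma_x\rangle_B^+-\eta|B|
  \qquad\text{and}\qquad
  \bigl\langle\,\bigl||S_B|-M\bigr|\,\bigr\rangle_B\le\eta|B| .
\end{equation}
\end{lemma}

\begin{proof}
Let $R=qw$. We first choose the integer $q\ge20$ large, then $w$, and then
$\ell$. The \emph{depth} of $x$ is $\min_i\mathrm{dist}(x_i,R\mathbb{Z})$. The
walls consist of the edges whose endpoints both have depth at most $6w$. A
\emph{cell} is a translate of $[0,R]^d$ by a vector in $R\zd$. For a cell $D$,
let $D_t$ be the cube of its sites of depth at least $t$. The sites of $D$ of
depth in $[3w,5w]$ form its \emph{shell}, and those of larger depth form its
\emph{core}. The numbers of wall edges and of non-core sites in $B$ are
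$O(|B|/q)$.

For $x$ in the core of $D$, let $A_x$ be the event $x\conn\partial D_{3w}$.
Define
\[
  Y:=\sum_{x\text{ in a core}}1_{A_x},\qquad
  M:=\sum_{D}\;\sum_{x\text{ in the core of }D}\phi^1_{D_w}(A_x).
\]
Since $\phi^1_{D_w}(A_x)\ge\langle\sigma_x\rangle_B^+$, the first claim in
\eqref{orderedeq} holds for large $q$.

\emph{Step 1: $Y$ is close to $M$.} Consider the cubes $\Lambda_w(z)$ with
$z\in w\zd$. If two of them are regular and their centres are neighbours in
$w\zd$, then their crossing clusters intersect. Let $\mathcal{R}$ be the event
that all these cubes with $z\in\partial D_{4w}$ are regular. It depends only on
the shell of $D$. An open path that traverses the shell passes within $w/2$ of
such a $z$, so on $\mathcal{R}$ it joins the crossing cluster of
$\Lambda_w(z)$. Thus, on $\mathcal{R}$, all traversing paths are connected
inside the shell. The boundary condition induced on the edges touching the core
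is then determined by the shell alone. Consequently, on $\mathcal{R}$, the
conditional probability of $A_x$ given the shell is the same under $\phi_B$ and
under $\phi^1_{D_w}$.

By Proposition~\ref{pure}(iii), the probability of $\mathcal{R}$ tends to one
under both measures as $w\to\infty$. The two measures are stochastically
ordered on $D_w$, and the cube of radius $w$ around any shell site contains
only wall edges. By Proposition~\ref{pure}(iv) and a monotone coupling, their
marginals on the shell differ by at most $d(R+1)^d\e^{-cw}$ in total variation.
Hence
\[
  |\phi_B(A_x)-\phi^1_{D_w}(A_x)|\le\varepsilon_w ,
\]
where $\varepsilon_w\to0$ uniformly in the remaining couplings. On the other
hand, $Y$ is stochastically dominated by a sum of independent bounded
contributions of the cells, with total mean $M$. So $\phi_B[(Y-M)_+]=o(|B|)$ as
$\ell\to\infty$, and
\[
  \phi_B\bigl[|Y-M|\bigr]=2\phi_B\bigl[(Y-M)_+\bigr]+M-\phi_B[Y]
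  \le\varepsilon_w|B|+o(|B|).
\]

\emph{Step 2: there is one large cluster.} Call a cell that does not touch
$\partial B$ \emph{fine} if $\Lambda_w(z)$ is regular for all its sites
$z\in w\zd$ of depth at most $4w$. By Proposition~\ref{pure}(iii), the
conditional probability of being fine, given the states of all cells that do
not touch the given one, tends to one as $w\to\infty$. By \cite{LiSc97}, the
fine cells dominate independent site percolation with density close to one. By
\cite{DePi96}, with probability tending to one as $\ell\to\infty$, the largest
connected set $\mathcal{K}$ of fine cells misses only a fraction of the cells,
and this fraction is arbitrarily small for large $w$. The crossing clusters in
the cells of $\mathcal{K}$ are contained in one cluster $\mathcal{G}$. It
contains every core site $x$ of these cells for which $A_x$ occurs.

Let $X$ be the number of sites of $B$ that are not in the core of a cell of
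$\mathcal{K}$. Call a cluster small if it lies in some
$D_{3w}\setminus\partial D_{3w}$. A core site $x$ lies in a small cluster
exactly when $A_x$ fails. Therefore $\bigl||\mathcal{G}|-Y\bigr|\le X$, and the
clusters that are neither small nor equal to $\mathcal{G}$ have total size at
most $X$. The small clusters contribute to $S_B$ a sum with mean zero and
variance at most $R^d|B|$. Altogether,
\[
  \bigl\langle\,\bigl||S_B|-M\bigr|\,\bigr\rangle_B
  \le2\phi_B[X]+\varepsilon_w|B|+o(|B|)\le\eta|B| .\qedhere
\]
\end{proof}

The probabilistic input is the decay of the cluster-size distribution. Suppose
that $\beta<\bh$. The Simon--Lieb inequality \cite{Lie80} gives
$m_{r+1}(0)\le\sum_{|y|=r}\langle\sigma_0\sigma_y\rangle_{\Lambda_r(0)}$, so
$\EE m_r(0)$ decays exponentially in $r$. In particular, all clusters are
almost surely finite.

Divide $\zd$ into \emph{blocks} $b=Lz+[0,L[^d$, $z\in\zd$. Let $b^+$ be the
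union of $b$ and the $3^d-1$ blocks around it. The block $b$ is \emph{crossed}
if $b\conn\partial b^+$ inside $b^+$. Let $g_b$ be the probability of this
under $\phi^1_{b^+}$. Since $g_b\le\sum_{x\in b}m_L(x)$, there is $c_1>0$ such
that
\[
  \EE g_b\le\gamma^{2\cdot3^d}\quad\text{with}\quad\gamma:=\e^{-c_1L}
\]
for all large $L$. Call $b$ \emph{bad} if $g_b>\gamma^{3^d}$, and \emph{good}
otherwise. Every finite set $F$ of blocks contains at least $3^{-d}|F|$ blocks
whose sets $b^+$ are disjoint. Independence and domination by wired measures
therefore give
\begin{equation}\label{blocks}
\begin{gathered}
  \PP(\text{all }b\in F\text{ are bad})\le\gamma^{|F|},\qquad
  \EE\phi(\text{all }b\in F\text{ are crossed})\le\gamma^{|F|},\\
  \phi(\text{all }b\in F\text{ are crossed})\le\gamma^{|F|}
  \quad\text{if all $b\in F$ are good}.
\end{gathered}
\end{equation}
Fix $C_0=C_0(d)$ such that at most $\e^{C_0s}$ connected sets of $s$ sites, or
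of $s$ blocks, contain a given one.

\begin{lemma}\label{size}
Let $\beta<\bh$. There are $C_2,c_2>0$ such that
\[
  \EE\phi(|C(T)|\ge s)\le\e^{C_2|T|-2c_2s}
\]
for all finite connected $T\ne\varnothing$ and all $s\ge1$. The same bound
holds for $\phi^1_\Lambda$ in place of $\phi$ if $\Lambda$ is a cube and
$T=\partial\Lambda$. Both statements also hold for constant couplings
$K<\beta_c$.
\end{lemma}

\begin{proof}
Fix $L$ with $\e^{C_0}\gamma\le\e^{-1}$. If $|C(T)|\ge s$, then $C(T)$ meets
all blocks of some connected set of $j=\lceil s/L^d\rceil$ blocks that contains
a fixed block meeting $T$. Those blocks for which $b^+\cap T=\varnothing$ are
crossed, and this excludes at most $3^d|T|$ blocks. By \eqref{blocks}, the
probability is at most
$\e^{C_0j}\gamma^{j-3^d|T|}\le\gamma^{-3^d|T|}\e^{-s/L^d}$. In the wired case,
the crossed blocks satisfy $b^+\subset\Lambda$, so the same argument applies.
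For constant couplings use Proposition~\ref{pure}(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{singular}]
By \eqref{frep}, $f'$ extends analytically to $\operatorname{Re}h>0$. The
function $\operatorname{Re}f'(\varepsilon+\mathrm{i}t)/\pi$ is the Poisson
integral of the symmetrised measure $\dd N$. If $f$ is analytic at the origin,
then $f'$ is purely imaginary on the imaginary axis near the origin, because
$f$ is real and even. Letting $\varepsilon\downarrow0$ shows that $N$ vanishes
near the origin. The converse is clear from \eqref{frep}. So $f$ is analytic at
$0$ if and only if $N(\theta)=0$ for some $\theta>0$. This criterion applies to
constant couplings as well.

Let $\beta<\bG$. All measures $\phi_U$ are dominated by the one with constant
couplings $\beta\Jm<\beta_c$. By Lemma~\ref{size}, \eqref{hyp} holds for all
$U$ with $\kappa=c_2$, $j_0\ge C_2/c_2$ and large $n$.
Proposition~\ref{zerofree} shows that $N$ vanishes near the origin.

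Let $\beta\ge\bG$ and $\theta>0$. By Proposition~\ref{pure}(ii) and the
criterion above, the model with constant couplings $\beta\Jm$ has a positive
density of zeros in $]0,\theta/2]$. So in this model some cube $B$ with
$\ell^d$ sites has more than $2d\ell^{d-1}$ zeros in $]0,\theta/2]$. Zeros
depend continuously on the couplings. Hence, in the random model,
$p:=\PP(N_B(\theta)>2d\ell^{d-1})>0$. Tile $\Lambda$ with translates of $B$,
and cut out only those tiles in which this event occurs. Each tile costs at
most $2d\ell^{d-1}$ edges. By Lemma~\ref{interlace}, $N_\Lambda(\theta)$ is at
least the number of these tiles, and so $N(\theta)\ge p/\ell^d>0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{phase}]
(i) We use a concavity argument of the kind found in \cite{AiCh87}. As a
function of $t=\tanh K_e$, the two-point function has the form
$(a+bt)/(1+ct)$. Griffiths' inequalities give $c\ge0$ and $b\ge ac$, so it is
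concave. Applying Jensen's inequality edge by edge, we bound
$\EE\langle\sigma_0\sigma_x\rangle_V$ by the two-point function for the
constant coupling $K$ with $\tanh K=\EE\tanh(\beta J_e)$. Now use
Proposition~\ref{pure}(i), and note that the hypothesis is an open condition on
$\beta$. It holds at $\bG$ because $J_e$ is not constant.

(ii) Monotonicity follows from that of $m_\beta(Q)$. If $\beta>\bG$, choose
$J_*<\Jm$ with $\beta J_*>\beta_c$. Conditioning every coupling on $J_e\ge J_*$
gives a product measure $Q$ with $H(Q)<\infty$ and $m_\beta(Q)>0$.

If $\beta<\bh$, Jensen's inequality and Lemma~\ref{size} give
\[
  \EE\exp\Bigl\{c_2\sum_{x\in\Lambda}\langle\sigma_x\rangle_\Lambda^+\Bigr\}
  \le\EE\phi^1_\Lambda\bigl[\e^{c_2|C(\partial\Lambda)|}\bigr]
  \le\e^{O(|\partial\Lambda|)} .
\]
Since $\langle\sigma_x\rangle_\Lambda^+\ge m_\infty(x)$, the entropy inequality
implies $c_2m_\beta(Q)|\Lambda|\le H_\Lambda(Q)+O(|\partial\Lambda|)$. Thus
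$I(\beta)\ge c_2$.
\end{proof}

Theorem~\ref{main} rests on the following pair of bounds. Only the first is
restricted to $\beta<\bh$.

\begin{lemma}[Upper bounds]\label{upper}
Let $\beta<\bh$ and $0<a<\pi I(\beta)/2$. There is $C_a<\infty$ such that
\[
  \EE N_\Lambda(\theta)\le C_a|\Lambda|\,\theta\,\e^{-a/\theta}
\]
for all cubes $\Lambda$ and all $\theta>0$.
\end{lemma}

\begin{lemma}[Lower bounds]\label{lower}
Let $\bG<\beta'<\beta$. If $\PP(J_e=\Jm)>0$, then $\bG<\beta'=\beta$ is allowed
as well. For every $A>\pi I(\beta')/2$ and all large $k$, the model at inverse
temperature $\beta$ satisfies
\[
  \liminf_{\Lambda\uparrow\zd}\frac{\EE s_k(\Lambda)}{|\Lambda|}
  \ge\Bigl(\frac{2k}{\e A}\Bigr)^{2k}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{phase}, we can choose $0<a<A<\infty$ as in the two lemmas.
Lemma~\ref{upper} gives $N(\theta)\le C_a\theta\e^{-a/\theta}$, which contains
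the upper bound in \eqref{order}. It also justifies dominated convergence in
\begin{equation}\label{moments}
  s_k:=\lim_{\Lambda\uparrow\zd}\frac{\EE s_k(\Lambda)}{|\Lambda|}
  =\int_0^\infty\frac{\dd N(\theta)}{\theta^{2k}}
  =(2k)^{2k}\int_0^\infty2k\,t^{2k-1}N\Bigl(\frac1{2kt}\Bigr)\,\dd t .
\end{equation}
The last integrand is at most $C_a(t\e^{-at})^{2k-2}\e^{-2at}$. In particular,
all $s_k$ are finite. By \eqref{frep}, $f$ is therefore smooth, and
$f^{(2k)}(0)=(-1)^{k-1}(2k)!\,s_k/k$. Since $t\e^{-at}\le1/(\e a)$, we have
\begin{equation}\label{twosided}
  \Bigl(\frac{2k}{\e A}\Bigr)^{2k}\le s_k
  \le C'_a\Bigl(\frac{2k}{\e a}\Bigr)^{2k}
\end{equation}
for large $k$, with $C_a'$ independent of $k$.

Choose $0<t_-<1/a<t_+$ with $t_\pm\e^{-at_\pm}<1/(\e A)$. The part of the last
integral in \eqref{moments} outside $[t_-,t_+]$ is $o((\e A)^{-2k})$. The part
inside is at most $t_+^{2k}N(1/(2kt_-))$. Hence
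$N(1/(2kt_-))\ge\frac12(\e At_+)^{-2k}$ for large $k$. Since $N$ is monotone,
\begin{equation}\label{liminf}
  \liminf_{\theta\downarrow0}\theta\ln N(\theta)\ge-\frac{\ln(\e At_+)}{t_-} .
\end{equation}
This completes the proof of \eqref{order}.

Under either additional hypothesis, $a$ and $A$ can be taken arbitrarily close
to $A_0:=\pi I(\beta)/2$. Then $t_\pm$ can be taken arbitrarily close to
$1/A_0$, and the right-hand side of \eqref{liminf} approaches $-A_0$. This
proves \eqref{exact}. Finally, \eqref{gevrey} follows from \eqref{twosided} and
Stirling's formula.
\end{proof}

The constant $I(\beta)$ enters Lemma~\ref{upper} through the pressure of the
local magnetisations. The function $m_r(0)$ is continuous and depends on
finitely many couplings. So the Gibbs variational principle
\cite[Chap.~15]{Geo11} gives, for $\lambda>0$,
\[
  \Pi_r(\lambda):=\lim_{\Lambda\uparrow\zd}\frac1{|\Lambda|}
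  \ln\EE\exp\Bigl\{\lambda\sum_{x\in\Lambda}m_r(x)\Bigr\}
  =\max_Q\Bigl\{\lambda\int m_r(0)\,\dd Q-H(Q)\Bigr\}.
\]
The second part of the next lemma is an inequality of Shearer type. It shows
that thin or irregular regions cannot do better than cubes.

\begin{lemma}\label{pressure}
\begin{enumerate}
\item If $0<\lambda<I(\beta)$, then $\Pi_r(\lambda)\to0$ as $r\to\infty$.
\item For all finite non-empty $\Sigma\subset\zd$, all $\lambda>0$ and all
$\eta\in\,]0,1[$,
\[
  \ln\EE\exp\Bigl\{(1-\eta)\lambda\sum_{x\in\Sigma}m_r(x)\Bigr\}
  \le\frac{|\Sigma|}{\eta}\,\Pi_r(\lambda).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The numbers $\Pi_r(\lambda)\ge0$ decrease with $r$. Suppose that their
limit is $\delta>0$, and let $Q$ be a weak limit point of the maximisers. Since
$H$ is lower semicontinuous and $m_r$ decreases with $r$, we have
$\lambda\int m_r(0)\,\dd Q-H(Q)\ge\delta$ for every $r$. Hence
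$\lambda m_\beta(Q)-H(Q)\ge\delta$, which contradicts $\lambda<I(\beta)$.

(ii) Select the sites $z\in\zd$ independently with probability
$p=\eta/|\Sigma|$. For a selected $z$, let $\Sigma_z$ be the set of sites of
$\Sigma+z$ that lie in no other selected translate of $\Sigma$. These sets are
disjoint. The $m_r(x)$ are non-negative increasing functions of $J$, so
Harris' inequality gives
\[
  \ln\EE\exp\Bigl\{\lambda\sum_{x\in\Lambda}m_r(x)\Bigr\}
  \ge\sum_{z\text{ selected},\ \Sigma+z\subset\Lambda}
  \ln\EE\exp\Bigl\{\lambda\sum_{x\in\Sigma_z}m_r(x)\Bigr\}.
\]
Given that $z$ is selected, each site of $\Sigma+z$ lies in $\Sigma_z$ with
probability $(1-p)^{|\Sigma|-1}\ge1-\eta$. The map
$(u_x)\mapsto\ln\EE\exp\{\lambda\sum_xu_xm_r(x)\}$ is convex and increasing. We
average over the selection and apply Jensen's inequality. The right-hand side
becomes at least $p|\Lambda|(1-o(1))$ times the left-hand side of the claim.
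\end{proof}

\begin{proof}[Proof of Lemma~\ref{upper}]
Fix $0<\lambda<I(\beta)$ and $\eta\in\,]0,1/5[$ such that
$(1-\eta)(1-5\eta)\lambda\pi/2>a$. The main task is to find $\kappa>0$ with
\begin{equation}\label{key}
  \PP\bigl(\phi(|C(0)|\ge n)>\e^{-\kappa n}\bigr)\le2\,\e^{-(1-5\eta)\lambda n}
  \qquad\text{for all large }n .
\end{equation}
We choose first $L$, then $r$, then $\kappa$, and finally let $n$ be large.

\emph{Step 1: a region that depends only on the couplings.} The following
construction is a variant of Vir\'ag's isolated cores \cite{Vir00}. Consider
finite connected sets of blocks that contain the block of the origin. The
\emph{score} of such a set is its number of bad blocks minus its number of good
blocks. By \eqref{blocks}, the probability that some set of $s\ge2$ blocks has
score at least $-1$ is at most $\e^{C_0s}2^s\gamma^{(s-1)/2}$. Put
$s_0:=\lceil5\lambda n/(c_1L)\rceil$. If $L$ is large, the sum of these bounds
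over $s\ge s_0$ is at most $\gamma^{s_0/5}\le\e^{-\lambda n}$.

Outside an event of probability $\e^{-\lambda n}$, there is therefore a set of
maximal score, and it has fewer than $s_0$ blocks. Let $\Sigma\subset\zd$ be
the union of its blocks. Then $|\Sigma|\le C_Ln$, with $C_L$ independent of $n$
and $r$. For large $L$, the number of possible sets $\Sigma$ is at most
$s_0\e^{C_0s_0}\le\e^{\eta\lambda n}$. In the next two steps the couplings are
fixed and lie outside the exceptional event.

\emph{Step 2: a large cluster lies mostly in $\Sigma$.} Let $F$ be the set of
blocks outside $\Sigma$ that meet $C(0)$. Adding $F$ to the blocks of $\Sigma$
gives a connected set. By maximality, at least half of the blocks of $F$ are
good. If $|C(0)|\ge n>(3L)^d$, all of them are crossed. By \eqref{blocks}, any
given $F$ thus occurs together with $|C(0)|\ge n$ with $\phi$-probability at
most $\gamma^{|F|/2}$. Each component of $F$ contains one of the at most
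$2ds_0$ blocks adjacent to $\Sigma$. Hence, for large $L$,
\[
  \sum_F\gamma^{|F|/4}
  \le\Bigl(1+\sum_{j\ge1}\e^{C_0j}\gamma^{j/4}\Bigr)^{2ds_0}
  \le\exp\{4d\,\e^{C_0}\gamma^{1/4}s_0\}.
\]
If $|C(0)\setminus\Sigma|\ge\eta n$, then $|F|\ge\eta n/L^d$. It follows that
\[
  \phi\bigl(|C(0)|\ge n,\ |C(0)\setminus\Sigma|\ge\eta n\bigr)
  \le\exp\Bigl\{-\frac{c_1\eta n}{4L^{d-1}}
  +4d\,\e^{C_0}\e^{-c_1L/4}s_0\Bigr\}\le\e^{-\kappa_1n}
\]
for some $\kappa_1>0$, provided that $L$ is large. We now fix $L$. By
Lemma~\ref{pressure}(i), we can also fix $r$ with
$C_L\Pi_r(\lambda)/\eta\le\eta\lambda$.

\emph{Step 3: $\Sigma$ is magnetised.} Let $Y$ be the number of $x\in\Sigma$
with $x\conn\partial\Lambda_r(x)$. Split $\Sigma$ into its residue classes
modulo $2r+1$. Within one class, the indicators of these events are dominated
by independent Bernoulli variables with means $m_r(x)$. Since
$|\Sigma|\le C_Ln$, Hoeffding's inequality gives
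\[
  \phi\Bigl(Y\ge\sum_{x\in\Sigma}m_r(x)+\eta n\Bigr)\le\e^{-\kappa_2n}
\]
for some $\kappa_2>0$. If $|C(0)|\ge n>(2r+1)^d$, then
$Y\ge|C(0)\cap\Sigma|$. Choose $0<\kappa<\min\{\kappa_1,\kappa_2,c_2\}$. Then
$\phi(|C(0)|\ge n)>\e^{-\kappa n}$ implies
\[
  \sum_{x\in\Sigma}m_r(x)\ge(1-2\eta)n .
\]
For a deterministic set $\Sigma$ with at most $C_Ln$ sites,
Lemma~\ref{pressure}(ii) and Markov's inequality bound the probability of this
event by
\[
  \exp\{-(1-\eta)(1-2\eta)\lambda n+\eta\lambda n\}\le\e^{-(1-4\eta)\lambda n}.
\]
A union bound over $\Sigma$ proves \eqref{key}.

\emph{Step 4: counting zeros.} Call $x$ a \emph{defect} if
$\phi(|C(x)|\ge n)>\e^{-\kappa n}$, or if $x$ lies in an $n$-piece $T$ with
$\phi(|C(T)|\ge jn)>\e^{-\kappa jn}$ for some integer $j\ge j_0$. By
Lemma~\ref{size} and Markov's inequality, the second possibility has
probability at most
\[
  n\,\e^{(C_0+C_2)n}\sum_{j\ge j_0}\e^{-c_2jn}\le\e^{-\lambda n}
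\]
if the constant $j_0$ is large. Let $U$ be the set of sites of $\Lambda$ that
are not defects. Since $\phi_U$ is dominated by $\phi$, the set $U$ satisfies
\eqref{hyp}.

For small $\theta$, take $n=\lfloor(1-\eta)\pi/2\theta\rfloor$, and set all
couplings at the defects to zero. The partition function becomes
$Z_U\cdot\cos^{|\Lambda\setminus U|}$, which has no zero in $[0,\theta]$ by
Proposition~\ref{zerofree}. Lemma~\ref{interlace} now gives
$N_\Lambda(\theta)\le2d\,|\Lambda\setminus U|$, and so
\[
  \EE N_\Lambda(\theta)\le6d\,|\Lambda|\,\e^{-(1-5\eta)\lambda n}.
\]
By the choice of $\lambda$ and $\eta$, this proves the lemma for small
$\theta$. For all other $\theta$ it follows from \eqref{apriori}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lower}]
Put $K_*:=\beta'\Jm>\beta_c$ and $J_*:=K_*/\beta$. In both cases of the lemma,
$p_*:=\PP(J_e\ge J_*)$ is positive. Both $H$ and $m_{\beta'}$ are averages over
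the ergodic decomposition \cite[Chap.~15]{Geo11}. So there is an ergodic $Q$
with $m:=m_{\beta'}(Q)>0$ and $\pi H(Q)/2m<A$. Choose first
$\varepsilon\in\,]0,1[$ and then $\eta\in\,]0,m/2[$ so small that
\begin{equation}\label{choice}
  A_1:=\frac{(1+\varepsilon)\pi}{2}\,
  \frac{H(Q)+\eta+\eta|\ln p_*|}{m-2\eta}<A
  \qquad\text{and}\qquad
  \frac{\pi\eta}{m-2\eta}<\sin\frac{\varepsilon\pi}{2}.
\end{equation}
Take the walls and a large cube $B$ from Lemma~\ref{ordered}.

Let $\mathcal{A}$ be the event that
$\sum_{x\in B}\langle\sigma_x\rangle_B^+\ge(m-\eta)|B|$ for the couplings
$\beta'J$. Since $\langle\sigma_x\rangle_B^+\ge m_\infty(x)$, the ergodic
theorem gives $Q(\mathcal{A})\to1$ as $B$ grows. The entropy inequality
$\ln\PP(\mathcal{A})\ge-(H_B(Q)+\ln2)/Q(\mathcal{A})$ then yields
$\PP(\mathcal{A})\ge\e^{-(H(Q)+\eta)|B|}$ for large $B$. Let $\mathcal{W}$ be
the event that $J_e\ge J_*$ on all wall edges of $B$. Both events are
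increasing, so Harris' inequality gives
\begin{equation}\label{cost}
  \PP(\mathcal{A}\cap\mathcal{W})
  \ge\exp\bigl\{-(H(Q)+\eta+\eta|\ln p_*|)\,|B|\bigr\}.
\end{equation}

On $\mathcal{A}\cap\mathcal{W}$, define $K_e:=K_*$ on the walls and
$K_e:=\beta'J_e$ elsewhere. Then $\beta'J\le K\le\beta J$ on $B$. For the
couplings $K$, Lemma~\ref{ordered} provides $M\ge(m-2\eta)|B|$. At
$\theta=(1+\varepsilon)\pi/2M$ we obtain
\[
  Z_B(\theta)=\langle\cos(\theta|S_B|)\rangle_B
  \le\cos(\theta M)+\theta\eta|B|
  \le-\sin\frac{\varepsilon\pi}{2}+\frac{\pi\eta}{m-2\eta}<0 .
\]
Thus the model with couplings $K$ has a positive zero below
\[
  \theta_B:=\frac{(1+\varepsilon)\pi}{2(m-2\eta)|B|}.
\]
By Proposition~\ref{LY}(ii), the model with couplings $\beta J$ satisfies
$s_k(B)\ge\theta_B^{-2k}$ on $\mathcal{A}\cap\mathcal{W}$. Together with
\eqref{choice} and \eqref{cost}, this shows that
$\EE s_k(B)\ge\theta_B^{-2k}\e^{-A_1/\theta_B}$.

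Now tile $\Lambda$ with translates of $B$, up to a remainder with
$o(|\Lambda|)$ sites, and remove the couplings between different parts. By
Proposition~\ref{LY}(ii) this can only decrease $s_k(\Lambda)$, and $s_k$ is
additive over decoupled parts. Hence
\[
  \liminf_{\Lambda\uparrow\zd}\frac{\EE s_k(\Lambda)}{|\Lambda|}
  \ge\frac{\theta_B^{-2k}\,\e^{-A_1/\theta_B}}{|B|}.
\]
Given a large $k$, let $B$ be the smallest admissible cube with
$\theta_B\le A/2k$. Then $|B|=O(k)$ and $1/\theta_B=(1+o(1))\,2k/A$. Since
$A_1<A$, the right-hand side is at least $(2k/A)^{2k}\e^{-2k}$ for large $k$.
\end{proof}

\end{document}
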